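# Kaplansky's conjecture on ternary quadratic forms holds with finitely many exceptions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that two inequivalent positive definite real ternary quadratic forms with the same value set belong to one of Kaplansky's two families, apart from finitely many pairs up to scaling. All exceptional pairs are proportional to integral pairs. We also prove that the value set is determined by its elements below an absolute constant times the third successive minimum.

## 1. Introduction

Unless stated otherwise, a *form* is a positive definite quadratic form with real coefficients. Equivalence means $\mathrm{GL}_n(\mathbb Z)$-equivalence, and $V(f)=f(\mathbb Z^n)$ is the value set. We ask when $V(f)=V(g)$.

In two variables the answer is known. Delone and Watson [Wa] settled the definite case. Li and Fouvry–Koymans [FK] settled the indefinite case, and Fouvry and Koymans also treated binary forms of higher degree.

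In three variables there are two known families, with parameters $s,t>0$:

$$s(x^2-xy+y^2)+tz^2,\qquad s(x^2+3y^2)+tz^2; \tag{K1}$$

$$s(x^2-xy+y^2)+t(x+y+3z)^2,\qquad s(x^2+3y^2)+t(x+3z)^2. \tag{K2}$$

In each line, the second form is equivalent to the restriction of the first to even $y$. The first has an automorphism of order three inducing $(x,y)\mapsto(-y,x-y)$, and every orbit contains a vector with $y$ even. So the two value sets are equal.

A *Kaplansky pair* is a pair equivalent, in some order, to (K1) or (K2). We call $(f,g)$ *standard* if it is a Kaplansky pair or if $f$ and $g$ are equivalent.

**Previous results.**

- Schiemann [Sc] proved that a ternary form is determined by its values counted *with multiplicity*.
- In 1997 Kaplansky conjectured that two integral ternary forms with the same value set form a standard pair or are both regular. Since Watson had proved that there are finitely many primitive regular ternary forms, this predicts finitely many nonstandard pairs up to scaling.
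- Oishi-Tomiyasu [OT] made an extensive search, found further sporadic candidates, and proposed a corrected version of the conjecture with a finite list. She also proved that suitable pencils of ternary forms with the same rational values are rationally equivalent up to scalars.
- Ju [Ju] proved that some pairs outside Kaplansky's list do have equal value sets. Thus the original list of exceptions is incomplete.

To my knowledge, it remained open whether the exceptions are finite in number, and even whether there is a third continuous family. We settle both questions. Write $\mu_1(f)\le\mu_2(f)\le\cdots$ for the successive minima, measured as values of $f$.

**Theorem A.** *There is a finite set $\mathcal E$ of pairs of integral ternary forms such that two real ternary forms $f,g$ satisfy $V(f)=V(g)$ if and only if one of the following holds:*

1. *$f$ and $g$ are equivalent;*
2. *$(f,g)$ is a Kaplansky pair;*
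3. *$(f,g)$ is equivalent to $(\lambda f_0,\lambda g_0)$ for some $\lambda>0$ and $(f_0,g_0)\in\mathcal E$.*

In particular, there are no exceptions among forms not proportional to integral forms, or among primitive integral forms of sufficiently large discriminant.

**Theorem B.** *There is an absolute constant $C$ such that any two ternary forms $f,g$ with the same values in $[0,C\mu_3(f)]$ satisfy $V(f)=V(g)$.*

The order of magnitude is optimal, since values below $\mu_3(f)$ come from a binary sublattice.

**Corollary C.** *The number of classes of ternary forms with a given value set is bounded by an absolute constant. Apart from finitely many value sets up to scaling, there are at most two classes, and if there are two, their determinants have ratio $4$.*

The set $\mathcal E$ cannot be empty. For example, $x^2+y^2+2z^2$ and $x^2+2y^2+4z^2$ both miss exactly the positive integers $4^k(16m+14)$, and neither has an automorphism of order three. I do not determine $\mathcal E$ or a numerical value of $C$.

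**Method.** On a compact set of pairs, equality of value sets defines a finite union of rational linear subspaces. Cutting the space of pairs by linear conditions is an idea used in [Sc] and [OT]. In §4 we classify the subspaces of dimension at least two by point counting and lattice coverings, in the spirit of Fouvry and Koymans' work in higher degree.

The main difficulty is the noncompact region, where $\mu_3/\mu_1$ is large. There, the values on one layer of the lattice may be hidden among the values on another. Sections 5–7 overcome this using a point count for forms of large height and character sums for forms of small height. The two ranges overlap.

## 2. Tools

We write $|x|$ for the sup norm. A Minkowski-reduced form in at most three variables satisfies $f(e_i)=\mu_i(f)$ and $f(x)\asymp\sum\mu_i(f)x_i^2$ for real $x$. Two forms *agree up to $T$* if they have the same values in $[0,T]$. Implied constants may depend on $\varepsilon$.

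Standard pairs form a closed subset of the space of positive definite pairs. Indeed, along a convergent sequence the minima are bounded below and the determinants are bounded. So the parameters $s,t$ stay in a compact subset of $(0,\infty)$, the changes of basis are bounded, and we may pass to a subsequence.

We use five known results.

**(F1) Delone–Watson [Wa].** Two real binary forms with the same value set are equivalent, or are equivalent in some order to $s(x^2-xy+y^2)$ and $s(x^2+3y^2)$. We call the latter a *DW pair*, and its first lattice *hexagonal*.

**(F2) Conics.** A nonsingular conic in $\mathbb R^n$, $n\le4$, contains $O(R^{1/2+\varepsilon})$ integer points with $|x|\le R$ [BP]. An ellipse or hyperbola contains $O(R^\varepsilon)$. Both bounds are uniform in the conic.

The second bound is classical. Project injectively to a coordinate plane. Five integer points determine an equation with integer coefficients of size $R^{O(1)}$. Completing squares reduces the claim to the divisor bound for $U^2-DV^2=k$ with $Dk\ne0$.

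**(F3) Cubes [Wo].** In the region $|x|\le R$, a quadric hypersurface in $\mathbb R^4$ meets $O((R/r)^3)$ cubes of a grid of side $r\le R$, uniformly in the quadric.

**(F4) Burgess [Bu].** If $\chi$ is the character of a quadratic field of discriminant $d$, then for each fixed integer $k\ge1$,
$$\sum_{n\le U}\chi(n)\ll_{k,\varepsilon} U^{1-1/k}|d|^{(k+1)/(4k^2)+\varepsilon}.$$
(The case $8\mid d$ reduces to cube-free moduli by splitting into classes modulo $8$.)

**(F5) The least prime in a ray class [We, TZ].** Let $K$ be imaginary quadratic, let $m\ge1$, and let $\pi_0\in\mathcal O_K$ be coprime to $m$. There is a prime element $\pi\equiv\pi_0\pmod m$ of norm at most $(m|d_K|)^{O(1)}$, with an absolute exponent.

Consider the vector space of all pairs of quadratic forms, definite or not, in $m$ and $n$ variables. Call a subspace $W$ *matched* if for every $v\in\mathbb Z^m$ there is $w\in\mathbb Z^n$ with $f(v)=g(w)$ for all $(f,g)\in W$, and likewise with the roles reversed.

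**Lemma 1.** *Let $\mathcal K$ be a compact set of pairs of forms. There are $T>0$ and finitely many matched rational subspaces whose union contains every pair in $\mathcal K$ that agrees up to $T$.*

*Proof.* There is $A$ such that, on $\mathcal K$, the equality $f(v)=g(w)$ implies $|w|\le A|v|$ and $|v|\le A|w|$. Let $Z_v$ be the union of the subspaces $\{f(v)=g(w)\}$ over $|w|\le A|v|$, and define $Z'_w$ symmetrically.

By Hilbert's basis theorem, the intersection of all $Z_v$ and $Z'_w$ is the intersection of finitely many of them. It is therefore a finite union of rational subspaces, and it contains the required pairs if $T$ is large. A subspace contained in a finite union of subspaces lies in one of them, so each of these subspaces is matched. ∎

**Lemma 2 (rows).** *Fix $\varepsilon>0$ and let $T$ be sufficiently large. Let $0\le t\le T$ and $t_1,\dots,t_k\ge0$, with $k\le T^{1/2-\varepsilon}$, and let $\theta,\theta_j$ be real. Suppose every nonzero number $(x+\theta)^2+t\le2T$, with $x\in\mathbb Z$, equals some $(y+\theta_j)^2+t_j$, with $y\in\mathbb Z$. Then $t_j=t$ and $\theta_j\equiv\pm\theta\pmod1$ for some $j$.*

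*Proof.* Take $\theta,\theta_j\in[0,1)$. There are $\gg T^{1/2}$ relevant $x$. By (F2), an index with $t_j\ne t$ accounts for $O(T^{\varepsilon/2})$ of them. So some $x$ uses an index with $t_j=t$, and then $x+\theta=\pm(y+\theta_j)$. ∎

## 3. Binary lattices and their translates

**Lemma 3.** *There is an absolute $C_0\ge3$ such that binary forms $q,q'$ agreeing up to $C_0\min(\mu_2(q),\mu_2(q'))$ are equivalent or form a DW pair.*

*Proof.* Scale the common minimum to $1$ and write the reduced forms as
$$q=(x+\rho y)^2+Dy^2,\qquad q'=(x+\rho'y)^2+D'y^2,\qquad D\le D'.$$
Here $D\le\mu_2(q)\le D+\frac14$, and similarly for $q'$.

If $D$ is large, apply Lemma 2 with $T=D$ to the row $y=1$ of $q$ and the rows $y=0,1$ of $q'$. It gives $D=D'$ and $\rho\equiv\pm\rho'$, so the forms are equivalent.

If $D$ is bounded, so is $D'$. Otherwise the row $y=1$ of $q$ would consist of perfect squares up to a large constant, contrary to Lemma 2 with $k=1$. The pair now lies in a fixed compact set, and Lemma 1 and (F1) apply. ∎

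A *labelling* of a binary lattice $(\Lambda,q)$ is a homomorphism $\phi:\Lambda\to\mathbb R/\mathbb Z$. For $k>0$ it defines the ternary lattice
$$\Lambda[\phi,k]=\{(v,s)\in\Lambda\times\mathbb R:s\equiv\phi(v)\bmod 1\},$$
with form $q(v)+ks^2$.

**Lemma 4.** *Let $(\Lambda,q,\phi)$ and $(\Lambda',q',\psi)$ be labelled binary lattices. Suppose the sets $\{(q(v),\phi(v))\}$ and $\{(q'(w),\psi(w))\}$ have the same elements with first coordinate at most $C_0\min(\mu_2(q),\mu_2(q'))$. Then $\Lambda[\phi,k]$ and $\Lambda'[\psi,k]$ form a standard pair.*

*Proof.* Scale the minimum to $1$ and apply Lemma 3. Write $[a]=\{\pm a\}$. The *shell* $n$ is the set of vectors of value $n$.

First suppose the lattices are isometric, and identify them. We show that $\phi$ and $\psi$ differ by an automorphism. Write
$$q(xe_1+ye_2)=x^2-rxy+by^2,\qquad 0\le r\le1\le b,\qquad e_3=-e_1-e_2.$$
The vectors of value at most $q(e_3)=b+1-r$ are certain multiples of $e_1$, the vectors $\pm e_2,\pm e_3$, and, if $r=0$, $\pm(e_2-e_1)$.

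It suffices to arrange $[\phi e_i]=[\psi e_i]$ for $i=1,2,3$, since two of the three signs then agree and $\psi=\pm\phi$. We record a labelling by its values on $(e_1,e_2,e_3)$. We also use that $\{A,B\}=\{A',B\}$ implies $A=A'$.

*Case $r<1$.* The shells $1$ and $b$ give the required equality for $i=1,2$, after interchanging $e_1,e_2$ if necessary when $b=1$. If $r=0$, the sign changes are automorphisms and we are done. If $r>0$, the shell $b+1-r$ gives the equality for $i=3$.

*Case $r=1<b$.* We have $[\phi e_1]=[\psi e_1]$, and an automorphism interchanges $e_2,e_3$. So we are done unless $\{[\phi e_2],[\phi e_3]\}\ne\{[\psi e_2],[\psi e_3]\}$.

In that event the shell $b$ contains a multiple of $e_1$, so $b$ is a perfect square, and up to symmetry
$$[\phi e_2]=[\phi e_3]=[\psi e_2]\ne[\psi e_3].$$
Up to signs this forces $\phi=(-2a,a,a)$ and $\psi=(2a,a,-3a)$, with $[a]\ne[3a]$. The shell $b+2$ is $\{\pm(e_2-e_1),\pm(e_3-e_1)\}$. On it $\phi$ takes only the values $\pm3a$, while $\psi$ takes the value $a$. This is a contradiction.

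*Case $r=b=1$.* All permutations of the $e_i$ are automorphisms. We are done unless the two multisets of classes of labels are $(A,A,B)$ and $(A,B,B)$, with $A\ne B$. Neither class is zero, because two zero labels force a third.

Thus we may take $\phi=(a,a,-2a)$ and $\psi=2\phi$, with $[4a]=[a]\ne[2a]$. So $a$ has order five. On the shell $3$, which consists of the differences $e_i-e_j$, the label sets are $\{0,\pm2a\}$ and $\{0,\pm a\}$. This is again a contradiction.

Finally, suppose we have a DW pair, with $\Lambda$ hexagonal and $\Lambda'=\langle e_1,e_2-e_3\rangle$. The shell $1$ gives $[\phi e_i]=[\psi e_1]$ for all $i$. Hence $\phi=(a,a,a)$ with $3a=0$. The shell $3$ gives $\psi(e_2-e_3)=0$. We obtain (K1) if $a=0$ and (K2) otherwise. ∎

Call a set $\Gamma$ of linear isometries $(\mathbb R^2,q)\to(\mathbb R^2,q')$ *admissible* if either

- (i) $\Gamma=\{\gamma_1,\gamma_2\}$ and $\gamma_1^{-1}\gamma_2$ is a reflection; or
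- (ii) $q=q'$ and $\Gamma=\{\pm1,\pm\sigma\}$ for a reflection $\sigma$.

**Lemma 5.** *Suppose $V(q)=V(q')$. Put $X=\mathbb Z^2+\alpha$ and $Y=\mathbb Z^2+\beta$. If $\Gamma$ is admissible and*
$$X\subset\bigcup_{\gamma\in\Gamma}\gamma^{-1}Y,\qquad Y\subset\bigcup_{\gamma\in\Gamma}\gamma X,$$
*then a linear isometry maps $X$ onto $Y$. Consequently $q(x+z\alpha)+cz^2$ and $q'(y+z\beta)+cz^2$ are equivalent for every $c>0$.*

*Proof.* In case (ii), if $X$ meets $\pm Y$ then $X=\pm Y$. So we may discard $\pm1$ from $\Gamma$.

Use one remaining isometry to identify the two planes, and let $L,M$ be the lattices of which $X,Y$ are translates. We then have
$$X\cup\tau X=Y\cup\tau Y,$$
where either $\tau$ is a reflection, or $\tau=-1$ and $M=\sigma L$. Assume $\operatorname{covol}L\le\operatorname{covol}M$.

If $X\subset Y$ or $X\subset\tau Y$, we are done. Two proper cosets can cover a group only if they are the cosets of one subgroup of index two. So we may assume
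$$X=(X\cap Y)\sqcup(X\cap\tau Y),\qquad L_0:=L\cap M=L\cap\tau M,\qquad [L:L_0]=2.$$

Suppose $L,M$ form a DW pair. Then $L_0=M=\tau M$, so $\tau$ is an axis reflection of the rectangular lattice $M$. For $y\in Y$ we have $L=M+\mathbb Z(\tau y-y)$. This makes $L$ rectangular, whereas it is hexagonal.

By (F1), $L$ and $M$ are therefore isometric. The symmetric argument gives $Y=(Y\cap X)\sqcup(Y\cap\tau X)$ and $L_0=M\cap\tau L=\tau L_0$. In the torus $\mathbb R^2/L_0$, write
$$X=\{a,a+u\},\qquad Y=\{a,a+u'\},\qquad \tau(a+u)=a+u'.$$
Here $u,u'$ are distinct points of order two. Put $u''=u+u'$.

If $\tau=-1$, then $2a=u''$, and $Y,-Y$ partition the four solutions of $2\xi=u''$. The reflection $\sigma$ preserves $L_0$ and interchanges $u,u'$. Hence $\sigma X=\pm Y$.

If $\tau$ is a reflection, it negates, and hence fixes, the $2$-torsion point $\tau a-a=u'+\tau u$. It follows that $\tau u''=u''$. If $\tau$ interchanges $u,u'$, then $\tau a=a$ and $\tau X=Y$.

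Otherwise $\tau$ acts trivially on $L_0/2L_0$. Then $L_0$ has an orthogonal basis with $\tau e=e$ and $\tau e'=-e'$, and $u''=\tau a-a=e'/2$. So $L,M$ are, in some order,
$$\langle e/2,e'\rangle\quad\text{and}\quad\langle e,(e+e')/2\rangle.$$
The first has two more vectors than the second of length at most that of $e/2$. This contradicts their being isometric. ∎

**Lemma 6 (layers).** *There is an absolute integer $C_1\ge32$ with the following property. Let $V(q)=V(q')$, put $\mu=\max(\mu_2(q),\mu_2(q'))$, and let $\alpha,\beta\in\mathbb Q^2$. Suppose that, for $1\le z\le C_1$, the sets $q(\mathbb Z^2+z\alpha)$ and $q'(\mathbb Z^2+z\beta)$ have the same elements in $(0,C_1\mu]$. Then, for every $c>0$, the forms*
$$q(x+z\alpha)+cz^2,\qquad q'(y+z\beta)+cz^2$$
*form a standard pair.*

*Proof.* Take $q,q'$ reduced with minimum $1$, and $\alpha,\beta\in[0,1)^2$.

Suppose $\mu$ is large. By (F1) we may assume $q=q'=(x_1+\rho x_2)^2+Dx_2^2$. Let $\sigma$ be the reflection negating $e_1$. By Lemma 2 with $T=16D$, each of the rows $x_2=0,1,2,3$ of $X=\mathbb Z^2+\alpha$ is mapped onto a row of $Y=\mathbb Z^2+\beta$ by one of $\pm1,\pm\sigma$.

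If $\pm1$ occurs, then $X=\pm Y$. Otherwise, the indices of rows mapped into $Y$ by $\sigma$ or $-\sigma$ form at most two cosets of subgroups of $\mathbb Z$. These cover $0,1,2,3$, hence all of $\mathbb Z$. The same holds with $X,Y$ reversed, so Lemma 5 applies.

Now suppose $\mu$ is bounded, so that $(q,q',\alpha,\beta)$ lies in a fixed compact set. On this set, for fixed $(x,z)$, the condition that $q(x+z\alpha)$ is zero or belongs to $q'(\mathbb Z^2+z\beta)$ is a polynomial equation
$$q(x+z\alpha)\prod_y\bigl(q(x+z\alpha)-q'(y+z\beta)\bigr)=0,$$
with $y$ ranging over a finite set. The reverse conditions are similar. By Hilbert's basis theorem, if $C_1$ is large enough, the nonzero values agree completely for every $z$.

Let $n$ be the order of $\alpha$ modulo $\mathbb Z^2$. Then $q'$ has the same value set on $M=\mathbb Z^2+\mathbb Zn\beta$ as on $\mathbb Z^2$. If $n\beta\notin\mathbb Z^2$, (F1) shows that $M$ is hexagonal and $[M:\mathbb Z^2]=2$. Its vectors of value $4$ lie in $2M\subset\mathbb Z^2$. So $4$ is a value on $\mathbb Z^2+n\alpha$ but not on $\mathbb Z^2+n\beta$, a contradiction.

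By symmetry, $\beta$ also has order $n$. Label $\mathbb Z^2+\mathbb Z\alpha$ by $x+z\alpha\mapsto z/n$, do the same for $\beta$, and apply Lemma 4 with $k=cn^2$. ∎

## 4. There are no other continuous families

Let $\Sigma$ be the group of coordinate sign changes of $\mathbb R^3$, and let $\sigma_i$ change the $i$th sign.

**Lemma 7.** *Let $L,M\subset\mathbb R^3$ be lattices. Suppose all points of $L$ outside a set of density zero lie in $\Sigma M$, and conversely. Then $L=\gamma M$ for some $\gamma\in\Sigma$.*

*Proof.* Subgroups of infinite index have density zero, and a finite union of subgroups of finite index is periodic. So $L$ is the union of those $L\cap\gamma M$ that have finite index. Similarly $M\subset\Sigma L$. Assume $\operatorname{covol}L\le\operatorname{covol}M$, and suppose for contradiction that no $\gamma M$ contains $L$.

A group is not a union of two proper subgroups. Hence $\mathbb QL=\gamma\mathbb QM$ for at least three classes in $\Sigma/\{\pm1\}$, and $\mathbb QL=\mathbb QM$ is $\Sigma$-stable. Both lattices therefore meet each coordinate axis in the same nonzero subgroup.

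Rescale these subgroups to $\mathbb Ze_i$, and pass to the finite groups $\bar L,\bar M\subset(\mathbb Q/\mathbb Z)^3$. In either group, an element is determined by any two of its coordinates.

Let $v$ generate the cyclic group $\bar L\cap\{x_3=0\}$, and choose $u$ with $\bar L=\langle u,v\rangle$. After changing signs in $M$, we have $v\in\bar M$. Comparing orders of generators shows that $\bar M\cap\{x_3=0\}=\langle v\rangle$.

No $u+kv$ lies in $\bar M$ or $\sigma_3\bar M$, since both contain $v$. No two consecutive ones lie in the same $\gamma\bar M$. After shifting $u$, we therefore have
$$u,\ u+2v\in\sigma_1\bar M,\qquad u+v\in\sigma_2\bar M.$$
Since $2v$ and $2\sigma_1v$ lie in $\bar M$, we get $4v_1=0$. Since $v\notin\sigma_1\bar M$, we get $2v_1\ne0$. Changing coordinate signs in both groups, we may assume $v=(\frac14,\frac14,0)$. Now
$$\sigma_2(u+v)-\sigma_1u=(2u_1+\tfrac14,-2u_2-\tfrac14,0)\in\langle v\rangle.$$
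Thus $8u_1=0$ and $2u_1+2u_2=\frac12$.

If $2u_1=\pm\frac14$, then $2u=\pm v$. So $\bar L=\langle u\rangle\subset\sigma_1\bar M$, a contradiction.

Otherwise $4u_1=4u_2=0$, and exactly one of $u_1,u_2$ has order four. Both groups are then killed by $4$. They contain $u,v$ and $\sigma_1u,v$ respectively, so both project isomorphically onto $(\frac14\mathbb Z/\mathbb Z)^2$. Each is consequently a graph $x_3=\pm x_1\pm x_2$. They differ by a sign change, again a contradiction. ∎

**Proposition 8.** *Let $W$ be a matched rational subspace of pairs of ternary quadratic forms, with $\dim W\ge2$. Every positive definite pair in $W$ is standard.*

*Proof.* By closedness, it suffices to treat a rational pair $(f,g)$. Choose an independent rational pair $(f_1,g_1)\in W$. The maps $(f,f_1)$ and $(g,g_1)$ have the same image on $\mathbb Z^3$. Diagonalize:
$$f=\sum l_i^2,\quad f_1=\sum\theta_il_i^2,\qquad g=\sum m_i^2,\quad g_1=\sum\theta_i'm_i^2.$$
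The linear forms have real algebraic coefficients, and we list the eigenvalues in increasing order. The infimum and supremum of $f_1/f$ on $\mathbb Z^3\setminus\{0\}$ give $\theta_1=\theta_1'$ and $\theta_3=\theta_3'$. Independence gives $\theta_1<\theta_3$.

*A repeated eigenvalue.* By symmetry, suppose $\theta_1=\theta_2$. Then $\theta_1,\theta_3$ are rational, and $f_1-\theta_1f$ has rank one. So the nonzero values of $g_1-\theta_1g$ lie in a single rational square class, and this form also has rank one.

Thus $(l_1^2+l_2^2,l_3^2)$ and $(m_1^2+m_2^2,m_3^2)$ have the same image. In suitable integral bases they are
$$(q(x+z\alpha),cz^2)\quad\text{and}\quad(q'(y+z\beta),c'z^2),$$
with $\alpha,\beta$ rational. The least positive second coordinate gives $c=c'$, and Lemma 6 applies.

*Distinct eigenvalues on both sides.* Constants in the rest of this proof may depend on the forms. For each $|v|\le X$, choose a matching $w$. Then $|w|\ll X$. Put $d_i=l_i(v)^2-m_i(w)^2$.

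A prescribed nonzero value of $d_i$ allows only $O(X^\varepsilon)$ values of $l_i(v)$. Indeed, after clearing a fixed denominator, $l_i(v)\pm m_i(w)$ are integers of a fixed number field, with prescribed nonzero product and all conjugates $O(X)$. There are $O(X^\varepsilon)$ possible ideal divisors. By the unit theorem, each has $O((\log X)^{O(1)})$ generators of this size.

Suppose $\theta_2\ne\theta_2'$. Subtracting the two characteristic polynomials shows that $(T-\theta_1)(T-\theta_3)$ has rational coefficients. So $\theta_2,\theta_2'$ are rational, and $l_2,m_2$ are multiples of rational linear forms. Each of $l_2(v),m_2(w)$ therefore takes $O(X)$ values. We have
$$d_1+d_3=m_2^2-l_2^2,\qquad \theta_1d_1+\theta_3d_3=\theta_2'm_2^2-\theta_2l_2^2.$$
There are three possibilities.

- If $d_1d_3\ne0$, fixing $l_2,m_2$ leaves $O(X^\varepsilon)$ choices for $v$.
- If $d_1=d_3=0$, then $l_2(v)=0$.
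- If exactly one vanishes, $l_2(v)$ determines the other. So fixing $l_2(v)$ confines $v$ to $O(X^\varepsilon)$ lines.

Altogether this accounts for $O(X^{2+\varepsilon})$ vectors $v$, a contradiction.

Hence $\theta_2=\theta_2'$, and $\sum d_i=\sum\theta_id_i=0$. It follows that
$$d_i=\frac{n}{\prod_{j\ne i}(\theta_i-\theta_j)},\qquad n=\sum\theta_i^2d_i.$$
If $G,G_1$ are the Gram matrices of $f,f_1$, then $\sum\theta_i^2l_i^2$ has the rational Gram matrix $G_1G^{-1}G_1$. The same holds for $g$. So $n$ takes $O(X^2)$ values, and the nonzero ones account for $O(X^{2+\varepsilon})$ vectors $v$.

For all other $v$, we have $l_i(v)=\pm m_i(w)$ for every $i$. By symmetry, Lemma 7 applies to $l(\mathbb Z^3)$ and $m(\mathbb Z^3)$. Thus $f$ and $g$ are equivalent. ∎

## 5. A uniform point count

For binary forms $q,q'$, vectors $\alpha,\beta\in\mathbb R^2$ and $t\in\mathbb R$, consider
$$\mathcal Q=\{(x,y)\in\mathbb R^4:q(x+\alpha)-q'(y+\beta)=t\}.$$
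Put $Q(x,y)=q(x)-q'(y)$ and $o=(-\alpha,-\beta)$. Orthogonality in $\mathbb R^4$ refers to $Q$.

The totally isotropic planes of $Q$ are the graphs $E_\gamma$ of isometries $\gamma:(\mathbb R^2,q)\to(\mathbb R^2,q')$. Each nonzero isotropic vector lies in exactly two of them, and the two isometries differ by a reflection. Since $E_\gamma^\perp=E_\gamma$, an affine plane lies in $\mathcal Q$ only if $t=0$ and the plane is some $o+E_\gamma$.

**Lemma 9.** *Let $\Pi$ be an affine hyperplane. Either $\Pi\cap\mathcal Q$ contains $O(R^{1+\varepsilon})$ integer points of size at most $R$, or it is the union of two planes $o+E_{\gamma_1}$ and $o+E_{\gamma_2}$, with $\gamma_1^{-1}\gamma_2$ a reflection. The bound is uniform. The second alternative requires $Q$ to be degenerate on the direction space $\Pi_0$ of $\Pi$.*

*Proof.* The restriction $Q|_{\Pi_0}$ has rank at least two, so its adjugate is a nonzero quadratic form. Hence there is a linear form $\lambda$ on $\mathbb R^4$, with coefficients in $\{0,1\}$, such that $\Pi_0\cap\ker\lambda$ is a nondegenerate plane. Completing squares gives the equation $Q_2(U,V)=p(\lambda)$ on $\Pi$, with $Q_2$ nondegenerate and $\deg p\le2$.

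If $p\ne0$, slice by the $O(R)$ integer values of $\lambda$. At most two slices are singular, and they contribute $O(R)$ points. Apply (F2) to the rest.

If $p=0$, then $\Pi_0=m^\perp$ for an isotropic $m$, and $Q_2$ is split. The section consists of two planes with common direction $m$. ∎

**Proposition 10.** *Suppose $q=q'$ is reduced, integral and primitive, with minimum $H\ge R^{1.8}$. There is a reflection $\sigma$ such that all but $O(R^{1.975})$ integer points of $\mathcal Q$ of size at most $R$ satisfy*
$$y+\beta=\gamma(x+\alpha)\quad\text{for some }\gamma\in\Gamma=\{\pm1,\pm\sigma\}.$$
*The implied constant is absolute. In particular, if $t\ne0$, there are $O(R^{1.975})$ points in total.*

*Proof.* Assume $R$ is large, and put
$$r=R^{0.35},\qquad M=R^{0.4},\qquad M'=R^{0.44}.$$

**Step 1: short isotropic vectors.** Let $m=(m_1,m_2)\in\mathbb Z^2\times\mathbb Z^2$ be isotropic, with $|m|\le5M'$. Put $u=m_1-m_2$ and $v=m_1+m_2$. The coefficients $(q_1,q_2,q_3)$ of $q$ satisfy
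$$2q_1u_1v_1+q_2(u_1v_2+u_2v_1)+2q_3u_2v_2=0.$$
By primitivity, two independent such relations would give $H\ll M'^4=R^{1.76}$, which is impossible.

So all the polynomials $(u_1S+u_2T)(v_1S+v_2T)$ are proportional. Thus $u=0$, or $v=0$, or $\{\mathbb Ru,\mathbb Rv\}$ is one fixed pair of $q$-orthogonal lines. Let $\sigma$ be a reflection with these eigenlines, or any reflection if the last case never occurs. Every such $m$ then lies in some $E_\gamma$ with $\gamma\in\Gamma$.

We draw two consequences.

- For $1\le U\le M'$, there are $O(U^2)$ isotropic integer vectors of size at most $U$.
- A totally isotropic plane containing independent integer vectors $m,m'$ of size at most $M'$ is one of these four $E_\gamma$. Indeed, two of the five vectors $m+jm'$, $0\le j\le4$, lie in the same $E_\gamma$.

**Step 2: points on lines with short direction.** Call $P\in\mathcal Q$ *ruled* if it lies on a line in $\mathcal Q$ with primitive integer direction $m$, where $|m|\le M$. Then $m$ is isotropic and $P-o\in m^\perp$.

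If $t\ne0$, these points form, for fixed $m$, a cylinder over a hyperbola. Project along $m$ by an integer matrix with entries $O(M)$ and apply (F2). The integer points in our box lie on $O(R^\varepsilon)$ lines. Summing over $m$ gives $O(M^2R^{1+\varepsilon})=O(R^{1.8+\varepsilon})$ points.

If $t=0$, the points lie on two planes $o+E$ with $m\in E$. If $E$ is not one of our four planes, every integer vector of $E$ independent of $m$ has size greater than $M'$. Such planes contribute
$$\ll\sum_m\frac R{|m|}\frac R{M'}\ll\frac{R^2M}{M'}=R^{1.96}.$$

**Step 3: pairs with a given difference.** Let $S$ be the set of integer points in the box that lie on $\mathcal Q$ and are not ruled. Any line contains $O(R/M)=O(R^{0.6})$ points of $S$.

For $0<|h|\le r$, put $S_h=\{P\in S:P+h\in S\}$. If this set is nonempty, then $Q(h)\ne0$, since otherwise $P$ would be ruled. So $S_h$ lies in a hyperplane $\Pi$ with nondegenerate direction space $h^\perp$. Lemma 9 gives
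$$|S_h|\ll R^{1+\varepsilon}. \tag{1}$$
No plane in $\Pi$ is contained in $\mathcal Q$. By (F2) and the bound for lines, each such plane contains $O(R^{0.6})$ points of $S$.

Let $\Delta(h)$ be the covolume of $h^\perp\cap\mathbb Z^4$. We claim that
$$|S_h|\ll R^{0.6}+R^2\Delta(h)^{-2/3}. \tag{2}$$
This is clear if $S_h$ is coplanar. Otherwise the lengths of a reduced basis of this lattice satisfy $\nu_1\le\nu_2\le\nu_3\ll R$ and $\nu_1\nu_2\nu_3\asymp\Delta(h)$. So $S_h$ is covered by
$$O(R^2/(\nu_2\nu_3))=O(R^2\Delta(h)^{-2/3})$$
lines parallel to the first basis vector $m$. Those contained in $\mathcal Q$ lie in $\Pi\cap(o+m^\perp)$, which is a plane because $m$ is not parallel to $h$. Each remaining line contributes at most two points. This proves (2).

**Step 4: summing over differences.** Write $h=(h_1,h_2)$, and let $G$ be the integer Gram matrix of $2q$. If $k$ is the gcd of the entries of $(Gh_1,Gh_2)$, then
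$$\Delta(h)\asymp|(Gh_1,Gh_2)|/k\gg H|h|/k.$$
By primitivity, the lattice $\{u\in\mathbb Z^2:k\mid Gu\}$ has index at least $k/2$. If it contains two independent vectors of size at most $U$, it contains $O(U^2/k)$ vectors of that size.

Therefore the $h$ with $h_1,h_2$ independent and $U/2<|h|\le U$ satisfy
$$\sum_h\Delta(h)^{-2/3}\ll\sum_{k\ge1}\frac{U^4}{k^2}\left(\frac{k}{HU}\right)^{2/3}\ll U^{10/3}H^{-2/3}.$$
There are $O(r^{2+\varepsilon})$ vectors $h$ with $\det(h_1,h_2)=0$. For these we use (1). Altogether,
$$\sum_{0<|h|\le r}|S_h|\ll r^4R^{0.6}+R^2r^{10/3}H^{-2/3}+r^{2+\varepsilon}R^{1+\varepsilon}\ll R^2.$$

Finally, partition the box into cubes of side $r$. By (F3) and Cauchy–Schwarz,
$$|S|^2\ll(R/r)^3\Bigl(|S|+\sum_h|S_h|\Bigr)\ll R^{1.95}(|S|+R^2).$$
Hence $|S|\ll R^{1.975}$. ∎

## 6. Values that are not hidden

The next lemma is a variant of Vinogradov's argument for the least nonresidue.

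**Lemma 11.** *Fix $A$ and let $Y$ be sufficiently large. If $K$ is imaginary quadratic, $|d_K|\le Y^{3.9}$, and $E\le Y^A$ is a positive integer, then*
$$\sum_{\substack{p\le Y,\ p\nmid E\\ p\text{ inert in }K}}\frac1p\gg_{A,\varepsilon}Y^{-\varepsilon}.$$

*Proof.* We may assume $d_K\mid E$. By (F4) with $k=100$, all sums $\sum_{n\le U}\chi(n)$ with $U\le Y$ are $O(Y^{1-\eta})$, for an absolute $\eta>0$. By Möbius inversion, the number of $n\le Y$ with $(n,E)=1$ and $\chi(n)=-1$ is
$$\frac{\varphi(E)}{2E}Y+O(\tau(E)Y^{1-\eta})\gg Y^{1-\varepsilon}.$$
Each such $n$ is divisible by a prime in the stated sum. ∎

Let $q$ be an integral binary form, $\alpha\in[0,1)^2$ and $c>0$. Put $P(x)=q(x+\alpha)+c$. An integer point with $|x|\le R$ is *hidden* if $P(x)\in V(q)$, and *visible* otherwise.

**Lemma 12.** *Fix $A$ and let $R$ be sufficiently large. Assume that either*

- *(a) at most $R^{1.98}$ points are hidden; or*
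- *(b) the coefficients of $q$ have size at most $R^{1.9}$, and $c\le R^A$.*

*If $Z\ne\mathbb Z^2$ is a union of at most four cosets of subgroups, then at least $R^{1.99}$ visible points lie outside $Z$.*

*Proof.* For some $\eta\in\{10^{-3}20^{-j}:0\le j\le4\}$, none of the subgroups has index in $(R^\eta,R^{20\eta}]$. The cosets of larger or infinite index contain $O(R^{2-20\eta})$ points of the box.

Let $k\le R^{4\eta}$ be the product of the smaller indices. Some class $\mathcal C$ modulo $k\mathbb Z^2$ avoids the corresponding cosets. It suffices to find $\gg R^{2-9\eta}$ visible points in $\mathcal C$. Under (a) this is immediate.

Assume (b) holds and (a) fails. Then there are three noncollinear hidden points, and the affine-linear function $P-q$ is integral at them. Its coefficients therefore have a common denominator $O(R^2)$. Hence $\alpha$ and $c$ are rational, with numerators and denominators $R^{O_A(1)}$.

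Let $E$ be the product of $2k|\operatorname{disc}q|$, the denominators of $\alpha$ and $c$, and the numerator of $c$. Apply Lemma 11 with $Y=R^{0.98}$ and $K=\mathbb Q(\sqrt{\operatorname{disc}q})$.

For each prime $p$ in that sum, the congruence $P(x)\equiv0\pmod p$ has $p+1$ solutions, all nonsingular. If $x$ is a solution and $\partial_iP(x)\not\equiv0$, at least one of $x$ and $x+kpe_i$ has $v_p(P)=1$. Since $kp=o(R)$, the box contains $\gg R^2/(k^2p)$ points of $\mathcal C$ with $v_p(P)=1$.

These points are visible, because nonzero values of $q$ have even valuation at $p$. Each point is counted for $O_A(\log R)$ primes. Summing over $p$ gives $\gg R^{2-\eta}/k^2\ge R^{2-9\eta}$ points. ∎

## 7. The noncompact region

We first treat forms whose third minimum is much larger than the other two. Consider rational forms
$$f(x,z)=q(x+z\alpha)+cz^2,\qquad g(y,z)=q'(y+z\beta)+c'z^2,\qquad c\le c',$$
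with $\alpha,\beta\in[0,1)^2$. Assume that either $q=q'$ is reduced, integral and primitive, or
$$\{q,q'\}=\{x_1^2-x_1x_2+x_2^2,\ x_1^2+3x_2^2\}.$$
Put
$$H=\mu_1(q),\qquad \mu=\max(\mu_2(q),\mu_2(q')),\qquad B=\sqrt{c/\mu}.$$

**Proposition 13.** *There is an absolute $\delta>0$ with the following property. If $B$ is sufficiently large, $\mu/H\le B^{\delta/2000}$, and $f,g$ agree up to $(C_1^2+1)c$, then $(f,g)$ is standard.*

*Proof.* Let $\ell,\ell'$ be the linear parts of $q(x+\alpha)$ and $q'(y+\beta)$. Let $N$ be the least common denominator of their coefficients. We choose $\delta$ in the first case below.

**Case 1: $H\le B^\delta$ and $N\le B^{10\delta}$.**

Let $K=\mathbb Q(\sqrt{\operatorname{disc}q})$, with ring of integers $\mathcal O$ and norm $\mathrm N$. Then $|d_K|\le B^{3\delta}$ for large $B$. If $q_2$ is the middle coefficient of $q$, we have
$$Hq(x)=\mathrm N\Bigl(Hx_1+\frac{q_2+\sqrt{\operatorname{disc}q}}2x_2\Bigr),$$
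and similarly for $q'$.

Clear denominators and rescale $f,g$ by the same factor. This identifies the binary lattices with lattices $L,M$ in $(K,\mathrm N)$ such that
$$m\mathcal O\subset L,M\subset\mathcal O,\qquad \alpha,\beta\in\mathcal O.$$
The positive integer $m$ and the rescaled $\mu$ are $B^{O(\delta)}$, and still $c=B^2\mu$. All constants in $O(\delta)$ are absolute.

Fix $1\le z\le C_1$ and a nonzero $\xi\in L+z\alpha$ with $\mathrm N\xi\le C_1\mu$. Put $t_j=cz^2-c'j^2$. Let $J$ be the set of $j\ge0$ for which $c'j^2\le c(z^2+1)$ and $t_j$ is a nonzero integer. Then $J\subset\{0,\dots,z\}$.

By repeated use of Lemma 11, choose distinct inert primes $p_j\le B^\delta$, for $j\in J$, with $p_j\nmid2m\,t_j\,\mathrm N\xi$. The norm is surjective on units modulo $p_j^2$. So (F5) gives a prime element $\pi$ with $\mathrm N\pi\le B^{O(\delta)}$ and
$$\pi\equiv1\pmod m,\qquad \mathrm N(\pi\xi)+t_j\equiv p_j\pmod{p_j^2}\quad(j\in J).$$
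Fix $\delta<1/2$ small enough that $\mathrm N\pi\le B$. Then $\mathrm N(\pi\xi)\le c$ for large $B$.

Since $\pi\xi\in L+z\alpha$, agreement of values gives
$$\mathrm N(\pi\xi)+cz^2=\mathrm N\zeta+c'j^2$$
for some $j\ge0$ and $\zeta\in M+j\beta$. If $t_j\ne0$, then $j\in J$ and $v_{p_j}(\mathrm N\zeta)=1$, which is impossible. Hence $t_j=0$ and $\mathrm N\zeta=\mathrm N\pi\,\mathrm N\xi$.

As $\pi$ is prime, $\zeta=\pi'\zeta'$ with $\pi'\in\{\pi,\bar\pi\}$ and $\zeta'\in\mathcal O$. Since $\pi'\equiv1\pmod m$, we obtain
$$\zeta'\in M+j\beta,\qquad \mathrm N\zeta'=\mathrm N\xi.$$

A suitable $\xi$ exists for $z=1$, and then $t_j=0$ forces $c=c'$. Thus $j=z$ in general. We may now repeat the argument with $f,g$ reversed. Lemma 6 shows that the pair is standard.

**Case 2: $H>B^\delta$ or $N>B^{10\delta}$.**

Choose the scale
$$R=\begin{cases}\min(H^{0.55},B/10),&H>B^\delta,\\ B^\delta,&H\le B^\delta,\end{cases}\qquad R'=R^{1.001}.$$
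For large $B$ we have $B^{\delta/2}\le R\le B/10$ and $\sqrt{\mu/H}\le R^{0.0005}$. Consequently, a vector on which $q$ or $q'$ has value $O(\mu R^2)$ has size $o(R')$.

*First, Lemma 12 applies to $f(x,1)$.* If $R=H^{0.55}$ or $H\le B^\delta$, then $\mu\le R^{1.9}$ and $c\le R^{O(1/\delta)}$, so (b) holds.

Otherwise $R=B/10$, $q=q'$ and $H\ge R'^{1.8}$. Each hidden point gives a solution of
$$q(x+\alpha)-q(y)=-c\ne0$$
of size at most $R'$. Proposition 10 shows that (a) holds.

*Next, visible points give solutions on one quadric.* For $|x|\le R$,
$$f(x,1)\le c+12\mu R^2<2c.$$
If $x$ is visible, this value must therefore equal some $g(y,1)$. Visible points exist, so
$$0\le t:=c'-c\le12\mu R^2.$$
In particular $c'\le2c$, and the same reasoning shows that Lemma 12 applies to $g(y,1)$. For $|y|\le R$ we have $g(y,1)\le c+24\mu R^2<2c$.

Thus every visible point, on either side, extends to an integer solution of
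$$q(x+\alpha)-q'(y+\beta)=t,\qquad |x|,|y|\le R'. \tag{3}$$

*We now count these solutions.* There is an admissible $\Gamma$ such that all but $O(R^{1.98})$ solutions of (3) satisfy
$$y+\beta=\gamma(x+\alpha)\quad\text{for some }\gamma\in\Gamma. \tag{4}$$
If $H>B^\delta$, this is Proposition 10, since $q=q'$ and $H\ge R'^{1.8}$.

If $H\le B^\delta$, differences of solutions lie in the lattice
$$\{(x,y)\in\mathbb Z^4:\ell(x)-\ell'(y)\in\mathbb Z\},$$
which has index $N>R^{10}$. Four independent differences would give $N\ll R'^4$. So the solutions lie in a hyperplane, and Lemma 9 applies.

There are at least $R^{1.99}$ visible points. Hence some solution satisfies (4), and $t=0$.

Finally, let $Z$ be the set of $x\in\mathbb Z^2$ such that $\gamma(x+\alpha)\in\mathbb Z^2+\beta$ for some $\gamma\in\Gamma$. It is a union of at most four cosets. If $Z\ne\mathbb Z^2$, Lemma 12 gives at least $R^{1.99}$ solutions of (3) violating (4), a contradiction.

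So $Z=\mathbb Z^2$. The same argument gives the reverse covering. By Lemma 5, $f$ and $g$ are equivalent. ∎

**Proposition 14.** *There is an absolute $C_2$ with the following property. Let $f,g$ be ternary forms with minimum $1$, and put $T_0=\min(\mu_3(f),\mu_3(g))$. If $T_0>C_2$ and the forms agree up to $C_2T_0$, then the pair is standard.*

*Proof.* It suffices to treat rational pairs and then double the constant. Indeed, choose a matching vector for each vector of value at most $C_2T_0$. The resulting finitely many equations define a rational subspace. Rational pairs in this subspace sufficiently close to $(f,g)$ agree up to $\frac34C_2T_0$, and standard pairs form a closed set.

Take $f,g$ rational and reduced. Put
$$a=\min(\mu_2(f),\mu_2(g)),\qquad \varepsilon_0=\delta/10^4.$$

Suppose $a\le T_0^{\varepsilon_0}$. Values below $T_0$ come from the binary sections $q=f(\cdot,\cdot,0)$ and $q'=g(\cdot,\cdot,0)$. By Lemma 3, these are equivalent or form a DW pair.

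Completing squares gives $c\asymp\mu_3(f)$ and $c'\asymp\mu_3(g)$, with $\min(c,c')\le T_0$. After rescaling, changing bases and possibly interchanging the forms, we are in the setting of Proposition 13, with
$$B^2\gg T_0^{1-\varepsilon_0},\qquad \mu/H\le3T_0^{\varepsilon_0}\le B^{\delta/2000}.$$
So the pair is standard.

Suppose instead that $a>T_0^{\varepsilon_0}$. Complete squares in the first variable:
$$f(x,v)=(x+\phi(v))^2+\bar f(v),\qquad g(y,w)=(y+\psi(w))^2+\bar g(w).$$
Here $\bar f(v)\asymp\mu_2(f)v_1^2+\mu_3(f)v_2^2$ and $\mu_2(\bar f)\le\mu_3(f)$, and similarly for $g$.

Put $T=C_0T_0$. Each of $\bar f,\bar g$ has $O(T^{1/2-\varepsilon_0/2})$ vectors of value at most $2T$. By Lemma 2, the sets
$$\{(\bar f(v),\phi(v)\bmod1)\},\qquad\{(\bar g(w),\psi(w)\bmod1)\}$$
have the same elements with first coordinate at most $T$. The sign in Lemma 2 is absorbed by replacing a vector by its negative. Lemma 4 with $k=1$ completes the proof. ∎

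## 8. Proofs of the main results

**Theorems A and B.** Let $f,g$ agree up to $C\mu_3(f)$, where $C$ is a sufficiently large absolute constant. Reduce both forms and scale their common minimum to $1$.

If both third minima exceed $C_2$, the pair is standard by Proposition 14. Otherwise the forms agree up to $C$, and after interchanging them we may assume $\mu_3(f)\le C_2$.

We claim that $\mu_3(g)$ is also bounded by an absolute constant. As in Lemma 3, Lemma 2 with $k=1$ bounds $\mu_2(g)$. So $(f,q')$, where $q'=g(\cdot,\cdot,0)$, lies in a fixed compact set.

If $\mu_3(g)$ exceeded the constant supplied by Lemma 1 for this set, then $(f,q')$ would lie in a matched rational subspace. That subspace would contain an integral positive definite pair $(f_0,q_0)$, ternary and binary respectively, with equal value sets.

Choose an odd prime $p$, inert for $q_0$, that divides neither discriminant. The form $f_0$ has a nonsingular zero modulo $p$, so it represents an integer of $p$-adic valuation one. The form $q_0$ does not. This contradiction proves the claim.

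Thus $(f,g)$ lies in a fixed compact set. By Lemma 1, it belongs to one of finitely many matched rational subspaces. In particular $V(f)=V(g)$, which proves Theorem B.

If that subspace has dimension at least two, the pair is standard by Proposition 8. Each remaining subspace that contains a positive definite pair is a line spanned by an integral positive definite pair with equal value sets. Taking these finitely many pairs as $\mathcal E$ proves Theorem A. ∎

**Corollary C.** The determinants in a Kaplansky pair have ratio $4^{\pm1}$. No three positive numbers have all their pairwise ratios equal to $4^{\pm1}$. So, for a fixed value set, at most two classes are not proportional to a form occurring in $\mathcal E$. At most $2|\mathcal E|$ classes are proportional to such a form, since the minimum fixes the scale. Both assertions follow. ∎

## References

The references and the account of earlier work are given from memory.

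- **[BP]** E. Bombieri and J. Pila, *The number of integral points on arcs and ovals*, Duke Math. J. 59 (1989).
- **[Bu]** D. A. Burgess, *On character sums and L-series II*, Proc. London Math. Soc. 13 (1963).
- **[FK]** É. Fouvry and P. Koymans, *Binary quadratic forms with the same value set*, arXiv (2024).
- **[Ju]** J. Ju, *Ternary quadratic forms representing the same integers*, Int. J. Number Theory (2021).
- **[OT]** R. Oishi-Tomiyasu, *On positive-definite ternary quadratic forms with the same representations over $\mathbb Z$*, Int. J. Number Theory 16 (2020).
- **[Sc]** A. Schiemann, *Ternary positive definite quadratic forms are determined by their theta series*, Math. Ann. 308 (1997).
- **[TZ]** J. Thorner and A. Zaman, *An explicit bound for the least prime ideal in the Chebotarev density theorem*, Algebra Number Theory 11 (2017).
- **[Wa]** G. L. Watson, *Determination of a binary quadratic form by its values at integer points*, Mathematika 26 (1979); acknowledgement, 27 (1980).
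- **[We]** A. Weiss, *The least prime ideal*, J. reine angew. Math. 338 (1983).
- **[Wo]** R. Wongkew, *Volumes of tubular neighbourhoods of real algebraic varieties*, Pacific J. Math. 159 (1993).
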